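# Orbits of positive action and contact forms in the full three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which energy levels of the Newtonian $n$-body problem with nonzero angular momentum are of contact type, after reduction by rotations and regularisation of binary collisions. The answer is the same in the plane and in space and holds for all positive masses. For three bodies, the contact levels are exactly the regular levels below the energy of Lagrange's equilateral relative equilibrium. Above this energy, and at every energy for four or more bodies, the reduced symplectic form is not even exact. The contact forms come from an explicit primitive whose action density is a sum of nonnegative terms. As consequences we bound the mean rotation of the triangle, bound the period of a periodic orbit by its action, and show that all planar periodic orbits have syzygies up to the largest Euler energy.

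**Contents**

1. Introduction
2. Energy hypersurfaces
3. Adapted frames
4. Action of orbits
5. Proof of main theorem
6. Consequences for periodic orbits

## 1 Introduction

The methods of Reeb dynamics apply to an energy level once it is known to be of contact type. In celestial mechanics this property has been studied mainly for the circular restricted three-body problem. Albers, Frauenfelder, van Koert and Paternain [AFKP12] established it for the bounded components of the planar problem, below and slightly above the first critical value. Cho, Jung and Kim [CJK20] did the same in space. For small mass ratios Liu and Salomão [LS26] reached the second critical value, and [Pre26, Section 5] covers all compact regular levels of the planar restricted problem. In the opposite direction, Nicholls [Nic21] used orbits of negative action to show that the spatial restricted problem is not of contact type at a given energy in $[-\sqrt2,0)$ if the mass ratio is small.

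All these results assume one massless body and two bodies on circles. What is true for the three-body problem itself? Its reduced energy levels are noncompact and have dimension five in the plane and seven in space. Their topology has been studied in detail [Sma70, MMW98], and for nonzero angular momentum their flows are not geodesic flows [MMO03]. To our knowledge it was not known whether they are Reeb flows. We prove the following, for arbitrary positive masses, in the plane and in space.

**Theorem 1.1.** *A regular reduced energy level of the regularised three-body problem with nonzero angular momentum is of contact type if and only if its energy is less than that of Lagrange's relative equilibrium with the same angular momentum.*

**Theorem 1.2.** *For four or more bodies, no regularised reduced energy level with nonzero angular momentum is of contact type.*

Theorem 5.2 gives the precise statements. The range in Theorem 1.1 extends past all three critical values of Euler. It therefore includes levels on which Hill's region allows every exchange of partners.

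We now fix notation. The gravitational constant and the total mass are $1$. In mass-weighted Jacobi coordinates $q=(q^1,\dots,q^{n-1})$ the Hamiltonian and the angular momentum are
$$
H(q,p)=\tfrac12|p|^2-U(q),\qquad J=\sum_\nu q^\nu\times p^\nu .
$$
Here $U=\sum_{i<l}m_im_l/|x_i-x_l|$, and $x_i$ are the positions of the bodies. We put $\lambda=p\,dq$ and $\omega=d\lambda$. Space is split as $\mathbb R^3=\mathbb C\times\mathbb R$ into a horizontal and a vertical part. In the planar problem all vertical parts vanish.

Fix $j>0$ and let
$$
Z_c=\{H=c,\ J=(0,0,j)\},\qquad \Sigma_c=Z_c/S^1,
$$
where $S^1$ acts by rotation about the vertical axis. Bars will denote the regularised spaces. The equilibria of the reduced flow are the relative equilibria. The moment of inertia $I=|q|^2$ satisfies the Lagrange–Jacobi identity
$$
\ddot I=|p|^2+2c=2U+4c. \tag{1}
$$

For three bodies and $e=(e',e'')\in\mathbb R^2$ write $q_e=e'q^1+e''q^2$, and likewise $p_e$. The three sides of the triangle are $q_{a_1},q_{a_2},q_{a_3}$ for fixed vectors $a_k\in\mathbb R^2$. Let $\rho_k=|q_{a_k}|$, let $w_k$ be the product of the masses at the ends of the $k$-th side, and let $W=w_1+w_2+w_3$. Lagrange's formula for the moment of inertia, applied to $q$ and to $p$, gives
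$$
|q|^2=\sum_k w_k\rho_k^2,\qquad H=\sum_k w_k\Big(\tfrac12|p_{a_k}|^2-\frac1{\rho_k}\Big). \tag{2}
$$
By Hölder's inequality
$$
|q|\,U(q)\ge W^{3/2}, \tag{3}
$$
with equality only for equilateral triangles. If the vertical component of $J$ is $j$, then
$$
H\ \ge\ \frac{j^2}{2|q|^2}-U\ \ge\ -\frac{(|q|U)^2}{2j^2}. \tag{4}
$$
Both are equalities at relative equilibria. These are the equilateral solutions of Lagrange and the three collinear solutions of Euler. Lagrange's solutions thus have the energy
$$
c_L=-\frac{W^3}{2j^2},
$$
and the three *Euler energies* are smaller than $c_L$.

Section 2 describes the regularised levels and finds a homological obstruction to contact forms. In Section 3 we attach to every state with $H<c_L$ its own pair of Jacobi vectors, chosen so that they carry the same angular momenta as in Lagrange's solution. In Section 4 this choice gives a primitive of $\omega$ for which every nonconstant piece of orbit has positive action. This is the main step. Section 5 turns the primitive into a contact form, and Section 6 contains the applications.

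Some ingredients are classical. Quadratic forms on the plane of Jacobi vectors, and the convexity of $U$ in the squared distances, belong to Lagrange's reduction as presented in [AC98]. The angular momenta of the sides change at a rate proportional to the area of the triangle, a fact that has been used to find syzygies, see [Tsy22]. The averaging in Section 5 goes back to Sullivan [Sul76] and McDuff [McD87]. It is applied to a nonnegative action density for the restricted problem in [Pre26].

## 2 Energy hypersurfaces

In this section we add the binary collisions to the energy level. We then compute the homology class of an orbit of the rotation group.

For a pair of bodies $i,l$ choose Jacobi coordinates $q=(\xi,\eta)$ in which $\xi$ is proportional to $x_i-x_l$. Then
$$
U=\frac g{|\xi|}+U',\qquad g^2=\frac{(m_im_l)^3}{m_i+m_l}, \tag{5}
$$
where $U'$ is smooth near every configuration in which only this pair collides. Following Moser [Mos70], put
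$$
p_\xi=\frac u{|u|^2},\qquad \xi=2\langle u,v\rangle u-|u|^2v .
$$
A direct computation gives
$$
|\xi|=|u|^2|v|,\qquad \langle\xi,p_\xi\rangle=\langle u,v\rangle,\qquad \xi\times p_\xi=u\times v,\qquad -\xi\,dp_\xi=v\,du .
$$
Hence $\lambda$, $J$ and $\langle q,p\rangle$ extend smoothly to $u=0$, $v\ne0$. So does
$$
K=|\xi|(H-c)=\tfrac12|v|-g+|u|^2|v|\big(\tfrac12|p_\eta|^2-U'-c\big).
$$

We obtain $\overline Z_c$ from $Z_c$ by adding, for every pair, the points with $u=0$, $|v|=2g$ and $J=(0,0,j)$ at which no other pair collides. At these points the Hamiltonian vector field of $K$ has $u$-component $v/(2|v|)\neq0$, while rotations preserve $\{u=0\}$. So $dK$ is independent of $dJ$ there, and collisions are isolated on every orbit. Rotations act freely wherever $J\ne0$.

It follows that $\overline\Sigma_c=\overline Z_c/S^1$ is a manifold away from the relative equilibria. The form $\omega$ descends to it. Its kernel is the oriented line field of the regularised flow.

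**Definition 2.1.** The level $\overline\Sigma_c$, or a component of it, is of *contact type* if it contains no relative equilibrium and carries a smooth 1-form $\alpha$ with $d\alpha=\omega$ which is positive in the direction of the flow.

Such a form is a contact form, and its Reeb flow is a positive reparametrisation of the regularised flow.

**Lemma 2.2.** *Let $n\ge4$, or let $n=3$ and $c>c_L$. Then some collision-free orbit of $S^1$ bounds a real 2-chain in $\overline Z_c$ which avoids the relative equilibria.*

*Proof.* The planar level is contained in the spatial one, so we work in the plane. Let $\mathfrak H\subset\mathbb C^{n-1}$ be the open Hill's region, consisting of the collision-free $q$ with
$$
U(q)+c-\frac{j^2}{2|q|^2}>0. \tag{6}
$$
The points of $Z_c$ over $q\in\mathfrak H$ have
$$
p=\frac{ijq}{|q|^2}+p',\qquad p'\perp iq,\qquad |p'|^2=2U+2c-\frac{j^2}{|q|^2}.
$$
None of them is a relative equilibrium, since $p'\ne0$. They form a sphere of dimension $2n-4\ge2$. So the projection $Z_c|_{\mathfrak H}\to\mathfrak H$ is an isomorphism on first homology.

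Let $\mathfrak H^+$ be the union of $\mathfrak H$ with all collision configurations $q\ne0$. This set is open. We claim that some rotation orbit in $\mathfrak H$ is contractible in $\mathfrak H^+$.

- If $n\ge4$, then $\mathfrak H^+$ contains $\{\xi=0,\ \eta\ne0\}\cong\mathbb C^{n-2}\setminus\{0\}$. This set is invariant and simply connected, so an orbit close to it will do.
- If $n=3$, then by (3) the supremum of the left side of (6) on any ray from the origin is at least $c-c_L>0$. Thus $\mathfrak H^+$ meets every ray in a nonempty open interval, and it is homotopy equivalent to $S^3$.

A contracting disc in general position meets the collision set transversely in finitely many points, at each of which just one pair collides. So the rotation orbit is homologous in $\mathfrak H$ to a signed sum of small meridians $\{|\xi|=\text{const},\ \eta=\eta_0\}$.

It remains to show that twice such a meridian has a lift which bounds in $\overline Z_c$. For $|u|\le\varepsilon$ set
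$$
\eta=\eta_0,\qquad p_\eta=i\big(j-\operatorname{Im}(\bar uv)\big)\frac{\eta_0}{|\eta_0|^2},
$$
and solve $K=0$ for a real $v$ near $2g$ by the implicit function theorem. This defines a disc in $\overline Z_c$. On its boundary $\xi=vu^2$, so the boundary projects to twice the meridian. $\square$

## 3 Adapted frames

In this section and the next, $n=3$. We introduce coordinates below the energy $c_L$ and prove the two inequalities on which the construction rests.

Let $\mathcal D$ be the set of all states $(q,p)$ such that $H<c_L$ and the vertical component of $J$ is $j$. The horizontal part of $J$ is left free. Collision configurations with finite $p$ are allowed in $\mathcal D$, with $H=-\infty$. These extra states are only used in deformation arguments.

Every state defines a quadratic form on $\mathbb R^2$,
$$
L(e)=\text{vertical component of } q_e\times p_e .
$$
On $\mathcal D$ its trace is $j$. Let $q^*$ be an equilateral triangle with unit sides and put
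$$
L_*(e)=\frac jW\,|q^*_e|^2 .
$$
The form $L_*$ is positive definite, and it has trace $j$ by (2). It is the value of $L$ on Lagrange's relative equilibrium. We use the same letters for the associated symmetric bilinear forms.

**Lemma 3.1.** *At every point of $\mathcal D$ we have $L\ne L_*$.*

*Proof.* If $L=L_*$, then $L(a_k)=j/W$, and so $|p_{a_k}|\ge j/(W\rho_k)$. Each bracket in (2) is then at least
$$
\frac{j^2}{2W^2\rho_k^2}-\frac1{\rho_k}\ \ge\ -\frac{W^2}{2j^2}.
$$
Summing gives $H\ge c_L$. $\square$

A nonzero traceless quadratic form on $\mathbb R^2$ has two perpendicular null lines. Hence there is a positively oriented orthonormal basis $(e_1,e_2)$ with
$$
(L-L_*)(e_1)=(L-L_*)(e_2)=0,\qquad \delta:=(L-L_*)(e_1,e_2)>0. \tag{7}
$$
It is unique up to a common sign and depends smoothly on the state. We call it the *adapted frame*, and denote the polar angle of $e_1$ by $\varphi\in\mathbb R/\pi\mathbb Z$. Put
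$$
j_1=L_*(e_1),\qquad j_2=L_*(e_2),\qquad b=L_*(e_1,e_2).
$$
These are functions of $\varphi$ alone. They satisfy $j_1+j_2=j$, $j_\nu>0$ and $b^2<j_1j_2$.

Let $z_\nu,P_\nu\in\mathbb C$ be the horizontal parts of $q_{e_\nu},p_{e_\nu}$. By (7) we have $\operatorname{Im}(\bar z_\nu P_\nu)=j_\nu>0$. So we can write
$$
z_\nu=r_\nu e^{i\theta_\nu},\qquad P_\nu=\Big(R_\nu+i\frac{j_\nu}{r_\nu}\Big)e^{i\theta_\nu},\qquad \psi=\theta_2-\theta_1,
$$
with $r_\nu>0$ and $R_\nu\in\mathbb R$. If $q^\perp,p^\perp$ denote the vertical parts of $q,p$, then
$$
|p|^2=R_1^2+R_2^2+\frac{j_1^2}{r_1^2}+\frac{j_2^2}{r_2^2}+|p^\perp|^2. \tag{8}
$$
From $2L(e_1,e_2)=\operatorname{Im}(\bar z_1P_2+\bar z_2P_1)$ we get
$$
2\delta=S\cos\psi+(r_1R_2-r_2R_1)\sin\psi-2b,\qquad S:=j_1\frac{r_2}{r_1}+j_2\frac{r_1}{r_2}. \tag{9}
$$
Since $S\ge2\sqrt{j_1j_2}>2|b|$, the right side of (9) is negative for $\psi=\pi$. So this value does not occur, and $\psi$ is a smooth function on $\mathcal D$ with values in $(-\pi,\pi)$.

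Finally, write $a_k=a_{k1}e_1+a_{k2}e_2$. Then
$$
\rho_k^2=a_{k1}^2r_1^2+a_{k2}^2r_2^2+2a_{k1}a_{k2}r_1r_2\cos\psi+|q^\perp_{a_k}|^2
$$
is affine in $\cos\psi$. With all other coordinates fixed, $U$ is therefore a convex function of $\cos\psi\in[-1,1]$, possibly infinite at the ends. Its derivative is
$$
\frac{\partial U}{\partial\cos\psi}=A\,r_1r_2,\qquad A:=-\sum_k\frac{w_ka_{k1}a_{k2}}{\rho_k^3}. \tag{10}
$$

**Lemma 3.2.** *At every collision-free point of $\mathcal D$,*
$$
S\cos\psi>2b\qquad\text{and}\qquad A>0 .
$$
*Moreover, decreasing $|\psi|$ while keeping the other coordinates fixed strictly decreases $H$.*

*Proof.* We deform the state by changing $R_1,R_2,\psi$, keeping the basis $(e_1,e_2)$ and $r_1,r_2,\theta_1,q^\perp,p^\perp$ fixed. The diagonal entries of $L-L_*$ in this basis stay zero, so the trace of $L$ stays $j$. The off-diagonal entry is given by (9). If $H$ never exceeds its initial value, the path lies in $\mathcal D$. By Lemma 3.1 the off-diagonal entry then never vanishes, so it stays positive.

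First shrink $R_1,R_2$ linearly to zero. By (8) this does not increase $H$. At the end of the path, (9) gives $S\cos\psi>2b$.

Next suppose $A\le0$. By convexity and (10), $U$ does not drop below its initial value when $\cos\psi$ decreases. The kinetic energy (8) does not depend on $\psi$. So we can increase $|\psi|$ to $\pi$ while (9) stays positive. This is impossible, and hence $A>0$.

The last statement follows from $A>0$ and convexity. $\square$

## 4 Action of orbits

The Liouville form does not descend to $\Sigma_c$, because it takes the value $j$ on the generator of rotations. We correct it by the differential of
$$
G=j\theta_1+j_2\psi\ \in\ \mathbb R/\pi j\mathbb Z. \tag{11}
$$
Changing the sign of the adapted frame adds $\pi$ to both $\theta_\nu$, so $G$ is well defined and smooth on $\mathcal D$. A rotation through the angle $\vartheta$ adds $j\vartheta$ to $G$. Therefore
$$
\alpha_0=\lambda-dG
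$$
descends to a primitive of $\omega$ on $\Sigma_c$ for every $c<c_L$.

### 4.1 The action density

**Proposition 4.1.** *At every collision-free point of $\mathcal D$ the function $f=\alpha_0(X_H)$ is*
$$
f=R_1^2+R_2^2+|p^\perp|^2+\frac{A\,r_1r_2}{2\delta}\,\sin\psi\,\big(S\sin\psi-2b\psi\big). \tag{12}
$$
*The last term is positive unless $\psi=0$.*

*Proof.* Along a solution the frame moves by $\dot e_1=\dot\varphi e_2$ and $\dot e_2=-\dot\varphi e_1$. For a fixed vector $e$, Newton's equations read
$$
\dot q_e=p_e,\qquad \dot p_e=-\sum_k\frac{w_k\langle a_k,e\rangle}{\rho_k^3}\,q_{a_k}.
$$
So the time derivative $\dot L$ of the form $L$ satisfies
$$
\dot L(e_1)=A\operatorname{Im}(\bar z_1z_2)=A\,r_1r_2\sin\psi .
$$
Differentiating $(L-L_*)(e_1)=0$ gives $\dot L(e_1)+2\delta\dot\varphi=0$, that is,
$$
\dot\varphi=-\frac{A\,r_1r_2}{2\delta}\sin\psi. \tag{13}
$$

From $\dot z_1=P_1+\dot\varphi z_2$ and $\dot z_2=P_2-\dot\varphi z_1$ we obtain
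$$
\dot\theta_1=\frac{j_1}{r_1^2}+\dot\varphi\,\frac{r_2}{r_1}\sin\psi,\qquad
\dot\theta_2=\frac{j_2}{r_2^2}+\dot\varphi\,\frac{r_1}{r_2}\sin\psi .
$$
Also $\frac{d}{dt}j_2=2L_*(e_2,\dot e_2)=-2b\dot\varphi$. Hence
$$
\dot G=j_1\dot\theta_1+j_2\dot\theta_2-2b\psi\dot\varphi
=\frac{j_1^2}{r_1^2}+\frac{j_2^2}{r_2^2}+\dot\varphi\,(S\sin\psi-2b\psi).
$$
Since $\lambda(X_H)=|p|^2$, equations (8) and (13) give (12).

The last term of (12) is even in $\psi$. For $0<\psi<\pi$, Lemma 3.2 gives $A>0$ and
$$
S\sin\psi-2b\psi>S(\sin\psi-\psi\cos\psi)=S\int_0^\psi s\sin s\,ds>0. \qquad\square
$$

### 4.2 Collisions

The adapted frame is not defined at the points added in Section 2. Nevertheless $G$ has a limit there.

**Lemma 4.2.** *For $c<c_L$ the functions $\psi$ and $G$ extend continuously to $\overline Z_c$, jointly in the state and in $c$. At a collision, $\psi=0$ and $G=j\arg\eta_h$, where $\eta_h$ is the horizontal part of $\eta$.*

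*Proof.* At a collision $\eta\times p_\eta=(0,0,j)$, so $\eta_h\neq0$. Consider collision-free states converging to this point.

We have $|p|^2=2U+2c=O(1/|\xi|)$, and $j_\nu$ is bounded below by the smaller eigenvalue of $L_*$. Thus
$$
r_\nu\ge j_\nu/|p|\ge\text{const}\cdot|\xi|^{1/2}.
$$
On the other hand, $z_\nu$ differs from a real multiple of $\eta_h$ by at most $|\xi|=o(r_\nu)$. So both $\theta_\nu$ tend to $\arg\eta_h$ modulo $\pi$, and $\sin\psi\to0$.

By Lemma 3.2,
$$
\cos\psi>\frac{2b}S\ge-\max_\varphi\frac{|b|}{\sqrt{j_1j_2}}>-1 .
$$
Hence $\psi\to0$, and the limit of $G$ follows from (11). $\square$

We define the *action* of a compact piece $\gamma$ of an orbit in $\overline\Sigma_c$ by
$$
\mathcal A(\gamma)=\int_{\tilde\gamma}\lambda-\Delta G .
$$
Here $\tilde\gamma$ is a lift to $\overline Z_c$, and $\Delta G$ is the continuous variation of $G$ along it. The result does not depend on the lift. Collisions are isolated, $\lambda$ is smooth and $G$ is continuous. Therefore
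$$
\mathcal A(\gamma)=\int_\gamma f\,dt, \tag{14}
$$
also when $\gamma$ passes through collisions. The information needed for the main proof is the following.

**Corollary 4.3.** *For $c<c_L$, every nonconstant piece of an orbit in $\overline\Sigma_c$ has positive action.*

*Proof.* Otherwise $f$ vanishes on a collision-free time interval. By (12), $R_1$, $R_2$, $p^\perp$ and $\psi$ vanish there. From
$$
0=\langle q^\perp,\dot p^\perp\rangle=-\sum_kw_k\rho_k^{-3}|q^\perp_{a_k}|^2
$$
we get $q^\perp=0$. By (13) the frame is constant, so $\dot r_\nu=R_\nu=0$. Only $\theta_1=\theta_2$ can vary. The solution is therefore a relative equilibrium, which is constant in $\overline\Sigma_c$. $\square$

## 5 Proof of main theorem

The form $\alpha_0$ is only nonnegative on the flow, and it need not be smooth at collisions. Both defects are removed by averaging. Since our levels are not compact, we include the argument.

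**Lemma 5.1.** *Let $X$ be a complete, nowhere vanishing vector field on a manifold $M$, with flow $\phi^s$. Let $a$ be a smooth and $h$ a continuous function on $M$ such that*
$$
F(x):=\int_0^1a(\phi^sx)\,ds+h(\phi^1x)-h(x)>0\qquad\text{for all }x .
$$
*Then there is a smooth function $k$ with $a+Xk>0$.*

*Proof.* Put
$$
k_0(x)=\int_0^1\Big(h(\phi^sx)+\int_0^sa(\phi^\sigma x)\,d\sigma\Big)ds .
$$
This function is continuous and differentiable along the flow, with $a+Xk_0=F$. In particular $Xk_0$ is continuous.

Choose a locally finite cover by relatively compact flow boxes $B_i$, $i\ge1$, and a subordinate partition of unity $\chi_i$. In the coordinates of $B_i$, convolution commutes with $X$. Mollifying $\chi_ik_0$ thus gives a smooth function $k_i$, supported in $B_i$, with
$$
|Xk_i-X(\chi_ik_0)|\le2^{-i-1}\inf_{B_i}F .
$$
Then $k=\sum_{i\ge1}k_i$ satisfies $a+Xk\ge F/2>0$. $\square$

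**Theorem 5.2.** *Consider the planar or spatial $n$-body problem with $n\ge3$, arbitrary positive masses and angular momentum $j>0$.*

1. *If $n=3$ and $c<c_L$, then every component of $\overline\Sigma_c$ which contains no Euler relative equilibrium is of contact type.*
2. *If $n=3$ and $c>c_L$, or if $n\ge4$ and $c$ is arbitrary, then $\omega$ is not exact on the regular part of $\overline\Sigma_c$. In the spatial case it is not exact on the regular part of $\Sigma_c$ either.*

*Consequently, $\overline\Sigma_c$ is of contact type if and only if $n=3$, $c<c_L$ and $c$ is not an Euler energy.*

*Proof.* For the first statement, let $M$ be such a component. Choose a complete vector field $X$ on $M$ which positively spans $\ker\omega$.

Over each member of a sufficiently fine open cover of $M$ there is a smooth function $G_i$ with values in $\mathbb R/\pi j\mathbb Z$ which transforms under rotations in the same way as $G$. By Lemma 4.2, $G_i-G$ lifts to a continuous real function $h_i$ on that member. With a partition of unity put $h=\sum\chi_ih_i$. The differences $h_i-h_l$ are smooth, so $G+h$ is smooth. Hence
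$$
\alpha_1=\lambda-d(G+h)
$$
descends to a smooth primitive of $\omega$ on all of $M$.

For $a=\alpha_1(X)$, the number $F(x)$ in Lemma 5.1 is the action of the orbit from $x$ to $\phi^1x$. It is positive by Corollary 4.3. The lemma gives a smooth function $k$ such that $\alpha=\alpha_1+dk$ satisfies $d\alpha=\omega$ and $\alpha(X)>0$.

For the second statement, suppose that $\alpha$ is a primitive of $\omega$, and let $\pi\colon\overline Z_c\to\overline\Sigma_c$ be the projection. The form $\lambda-\pi^*\alpha$ is closed, and its integral over every orbit of $S^1$ is $2\pi j\neq0$. This contradicts Lemma 2.2. In space the collision set $\{u=0\}$ has codimension three in $\overline Z_c$. The 2-chain can then be moved off it, and the same contradiction arises on $\Sigma_c$.

The remaining level, $n=3$ and $c=c_L$, contains Lagrange's relative equilibrium. $\square$

**Remark 5.3.** In the plane the case $j=0$ is elementary. The form $-q\,dp$ descends to the quotient and is smooth at collisions. It takes the value $U$ on $X_H$ and the value $g+|\xi|U'$ on $X_K$. So every planar level with zero angular momentum is of contact type, for every $n$.

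**Remark 5.4.** In the plane, the second statement needs the regularisation. Without collisions, $\lambda-j\,d\arg(x_1-x_2)$ is always a primitive. We also make no claim about the behaviour of the contact forms at infinity, which a Floer theory on these levels would have to control.

## 6 Consequences for periodic orbits

Here $n=3$ and $c<c_L$. Solutions are continued through binary collisions. Since $j\ne0$, Sundman's theorem [Sun13] says that they then exist for all time, with finitely many collisions in each bounded time interval. A *periodic orbit* is a nonconstant closed orbit in $\overline\Sigma_c$, and $T$ denotes its period in physical time.

### 6.1 Rotation of the triangle

Let $Q\in\mathbb C$ be the sum of the squares of the three sides of the horizontally projected triangle. It vanishes only if this triangle is equilateral or a point. A point is excluded by $j\ne0$. For an equilateral projection with side $s$ we have
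$$
H\ge \frac{j^2}{2Ws^2}-\frac Ws\ge c_L .
$$
So $\theta=\frac12\arg Q\in\mathbb R/\pi\mathbb Z$ is defined on $\mathcal D$. It is also defined at collisions, where it equals $\arg\eta_h$.

Geometrically, $\theta$ is the direction of the major axis of the Steiner ellipse of the projected triangle. For a degenerate triangle it is the direction of its line. Let $\Theta$ denote the continuous variation of $\theta$ along a piece of a solution.

**Lemma 6.1.** *The difference $\theta-G/j$ lifts to a continuous function $\overline\Sigma_c\to(-\pi,\pi)$.*

*Proof.* We have $Q=\sum_k(a_{k1}z_1+a_{k2}z_2)^2=e^{i(2\theta_1+\psi)}B(\psi)$, where
$$
B(\psi)=\beta_1e^{-i\psi}+\beta_0+\beta_2e^{i\psi}.
$$
The coefficients $\beta_i$ are real and independent of $\psi$, and $B(0)>0$.

Suppose $B(\psi)\in(-\infty,0]$. Then $\psi\ne0$, so $\beta_1=\beta_2$ and $B$ is real-valued. Hence $B$ has a zero between $0$ and $\psi$. By Lemma 3.2 this gives a point of $\mathcal D$ with $Q=0$, which is impossible.

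So the principal argument of $B$ is continuous, and
$$
\Big(\frac12-\frac{j_2}j\Big)\psi+\frac12\operatorname{Arg}B
$$
is the required lift. Each of its two terms has modulus less than $\pi/2$. At collisions it tends to zero by Lemma 4.2. $\square$

In particular, every piece of a solution satisfies
$$
\Big|\mathcal A-\int|p|^2dt+j\Theta\Big|<2\pi j. \tag{15}
$$

**Theorem 6.2.** *Let $c<c_L$. Every periodic orbit has action $\mathcal A=2|c|T-j\Theta$, and therefore*
$$
\frac\Theta T<\frac{2|c|}j .
$$
*For every solution that is bounded for $t\ge0$, the variation of $\theta$ on $[0,t]$ is at most $2|c|t/j+\mathrm{const}$.*

*Proof.* By (1), $\int|p|^2dt=2|c|\Delta t+\Delta\dot I$. On a periodic orbit, both $\dot I$ and the function of Lemma 6.1 return to their initial values. This gives the formula for $\mathcal A$, and Corollary 4.3 gives the inequality.

For a bounded solution, $\ddot I\ge4c$ implies $\dot I(t)\le I(t+1)-I(t)+2|c|$. So $\dot I$ is bounded above. Now use (15) and $\mathcal A\ge0$. $\square$

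The constant cannot be improved: Euler's relative equilibria rotate with angular velocity exactly $2|c|/j$.

### 6.2 Period and action

On a compact contact level the period of an orbit is bounded by a multiple of its action. We show that this remains true on our noncompact levels. Let $C\subset(-\infty,c_L)$ be a compact set containing no Euler energy.

We first describe the states with energy in $C$ and large $|q|$. Since $U\ge|c|$, one pair has bounded distance. Use its Jacobi coordinates. Then $U'\to0$ as $|q|\to\infty$, so for large $|q|$
$$
\tfrac12|p_\xi|^2-\frac g{|\xi|}\le c+U'<c_L .
$$
It follows that
$$
\frac g{|\xi|}>|c_L|,\qquad |\xi|^2|p_\xi|^2\le2g|\xi|-2|c_L||\xi|^2\le\frac{g^2}{W^3}\,j^2. \tag{16}
$$
As the total mass is $1$, we have $W>m_im_l/(m_i+m_l)$. By (5) this gives $g^2<W^3$.

Hence $\eta\times p_\eta=J-\xi\times p_\xi$ lies in a ball about $(0,0,j)$ of fixed radius less than $j$. Since $\eta$ is perpendicular to this vector,
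$$
|\eta\times p_\eta|\le2j,\qquad |\eta_h|\ge\text{const}\cdot|\eta|. \tag{17}
$$

**Theorem 6.3.** *There is $\kappa>0$ such that every periodic orbit with energy in $C$ satisfies $\mathcal A\ge\kappa T$. Every sequence of periodic orbits with energies in $C$ and bounded actions has a subsequence which converges, after time shifts, to a periodic orbit.*

*Proof.* We have $\langle q,p\rangle=r_1R_1+r_2R_2+\langle q^\perp,p^\perp\rangle$. So (12) gives
$$
\Big(\frac{d|q|}{dt}\Big)^2\le f. \tag{18}
$$

Suppose that $\mathcal A/T\to0$ along a sequence of periodic orbits. Put $\tau=10j/|c_L|$. The action of a time interval of length $\tau$, averaged over its starting time, is $\tau\mathcal A/T$. After time shifts, the actions of the intervals $[0,\tau]$ therefore tend to zero. By (18) the oscillation of $|q|$ on $[0,\tau]$ tends to zero as well. Along a subsequence, $|q|$ tends uniformly on $[0,\tau]$ to a constant in $[0,\infty]$. We exclude the three possibilities in turn.

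*The limit is zero.* By (1) and (3), $\ddot I\to\infty$ uniformly on $[0,\tau]$. Since $\dot I$ is continuous at collisions, this contradicts $I\to0$.

*The limit is infinite.* The same pair is close throughout $[0,\tau]$. By (16),
$$
\frac d{dt}\langle\xi,p_\xi\rangle=|p_\xi|^2-\frac g{|\xi|}+o(1)\le|p|^2-|c_L|+o(1),\qquad |\langle\xi,p_\xi\rangle|\le j .
$$
Thus $\int_0^\tau|p|^2dt\ge8j-o(1)$. By (17), $\theta-\arg\eta_h=o(1)$ and $\frac d{dt}\arg\eta_h=O(|\eta|^{-2})$. So $\Theta\to0$. Now (15) shows that the action of $[0,\tau]$ is at least $(8-2\pi)j-o(1)$, a contradiction.

*The limit is finite and positive.* By (18) there are collision-free times in $[0,\tau/2]$ at which $\langle q,p\rangle\to0$. Along a subsequence, the energies converge and the configurations at these times converge to some $q\neq0$.

If this configuration is collision-free, the momenta are bounded. If it is a binary collision, then $|p|^2=2g/|\xi|+O(1)$ gives $|\xi||p_\xi|\to0$. Hence $\langle\eta,p_\eta\rangle$ and $\eta\times p_\eta$ are bounded, and so is $p_\eta$. It follows that $u\to0$ and $|v|\to2g$.

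In both cases a subsequence of the states converges to a point of $\overline Z_c$ with $c\in C$. A short collision-free piece of its forward orbit is a limit of pieces whose actions tend to zero. This contradicts Corollary 4.3, and the first statement follows.

For the second statement, the periods are now bounded. By (18) so is the oscillation of $|q|$ along each orbit. Suppose that $|q|\to\infty$ along a subsequence. By (17),
$$
\frac{d^2|\eta|}{dt^2}=\frac{|\eta\times p_\eta|^2}{|\eta|^3}+\frac{\langle\eta,\nabla_\eta U'\rangle}{|\eta|}
=-\frac{g'+o(1)}{|\eta|^2},
$$
where $g'>0$ depends only on the masses and the pair. Then $|\eta|$ is strictly concave and periodic, which is impossible. So $|q|$ is uniformly bounded.

Start each orbit at a maximum of $I$. By (1) this is not a collision, and $U\le2|c|$ there. These initial states lie in a compact collision-free set. So along a subsequence they converge, and the periods converge too. The limit state is not an equilibrium, hence the limit period is positive. The limit solution exists for all time, and by continuity of the regularised flow it is periodic. $\square$

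In the principle of natural termination of Strömgren and Wintner [Win31], a family of periodic orbits may end because its period or its size becomes infinite. Below $c_L$, a family parametrised by the energy can do so at a finite energy only if this is an Euler energy.

**Corollary 6.4.** *Let $[c_0,c_1]\subset(-\infty,c_L)$ contain no Euler energy, and let $\gamma_c\subset\overline\Sigma_c$, $c_0<c<c_1$, be a smooth family of periodic orbits. Then the periods and sizes of the $\gamma_c$ are bounded. At either end of the interval a subsequence converges to a periodic orbit.*

*Proof.* On the cylinder swept out by the family we have $\omega(\partial_c\gamma,\partial_t\gamma)=dH(\partial_c\gamma)=1$ away from collisions. So Stokes' theorem gives $d\mathcal A/dc=T$. By Theorem 6.3, $0<d\mathcal A/dc\le\mathcal A/\kappa$. Thus $\mathcal A$ is bounded, and Theorem 6.3 applies. $\square$

### 6.3 Syzygies

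A syzygy is an instant at which the three bodies are collinear. Binary collisions count as syzygies. Montgomery [Mon02] showed that bounded solutions with zero angular momentum and without triple collision have infinitely many of them. Nicholls [Nic18] found syzygies on all periodic orbits in the bounded Hill's region of the planar restricted problem below the second critical value. By (13) and Lemma 3.2, the adapted frame turns monotonically between syzygies. This gives a result for the full problem which reaches the last collinear critical value.

**Theorem 6.5.** *In the planar three-body problem, every periodic orbit whose energy is at most the largest Euler energy has a syzygy.*

*Proof.* Consider a periodic orbit with $c<c_L$ and without syzygies. Then $\sin\psi\ne0$, so $\dot\varphi\ne0$. During one period $\varphi$ therefore changes by a nonzero multiple of $\pi$.

At each time, replace $\psi$ by $0$. By Lemma 3.2 the new state has energy less than $c$. Its configuration is collinear:
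$$
q_e=e^{i\theta_1}\langle r_1e_1+r_2e_2,\,e\rangle .
$$
The shape of this configuration is the line in $\mathbb R^2$ spanned by $r_1e_1+r_2e_2$. This line has polar angle $\varphi+\arctan(r_2/r_1)$, so every collinear shape occurs during one period.

At each of Euler's three shapes, (4) shows that the energy of the new state is at least the corresponding Euler energy. Hence $c$ exceeds all three Euler energies. $\square$
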